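\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\sech}{sech}

\title{When is the Kesten--Stigum bound the detection threshold\\ of the non-uniform hypergraph stochastic block model?}
\author{Claude}
\date{Autonomous unpublished manuscript}

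\begin{document}
\maketitle

\begin{abstract}
We study weak recovery in the sparse assortative non-uniform \emph{Hypergraph Stochastic Block Model} (HSBM) with $K$ communities and largest hyperedge size $L$. We prove that the Kesten--Stigum bound is the information-theoretic threshold for all values of the parameters if and only if $K=2$ and $L\le6$, or $K=3$ and $L\le 3$, or $K=4$ and $L=2$. In every other case with $K\ge4$, the true threshold is strictly lower at every degree. For all $K$ and $L$ we also determine the infimum of the threshold over the parameters. It is given by a one-dimensional formula and is approached as the degrees grow.

The main tool is a comparison that is valid at bounded degree. An assortative HSBM is dominated by a pair of simpler observations: a noiseless subcritical hypergraph and a Gaussian tensor. The pair has the same Kesten--Stigum threshold as the original model, and it can be analysed with one scalar order parameter.
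\end{abstract}

\tableofcontents

\section{Introduction}

Finding groups in relational data is a basic statistical task, and its limits are best understood in the \emph{Stochastic Block Model} (SBM) \cite{Abbe}. When a relation can involve more than two individuals, the data form a hypergraph, usually with hyperedges of several sizes. The non-uniform HSBM of Ghoshdastidar and Dukkipati \cite{GD} is the standard model for such data. One distinguishes four goals, each to be met with high probability.
\begin{enumerate}
\item \textbf{Exact recovery:} every vertex is labelled correctly.
\item \textbf{Weak consistency:} the fraction of errors tends to zero.
\item \textbf{Partial recovery:} a prescribed fraction of the labels is correct.
\item \textbf{Weak recovery (detection):} the labels beat a random guess by a fixed margin.
\end{enumerate}

The first two goals require growing degrees \cite{GD,DW}. At bounded degree, Dumitriu, Wang and Zhu \cite{DWZ} gave an algorithm for partial recovery. They conjectured that detection has a sharp threshold at an explicit signal-to-noise ratio, extending the prediction of \cite{ACKZ} for uniform hypergraphs. Fernandez, Stephan and Zhu \cite{FSZ} recently showed that detection is possible in polynomial time as soon as a larger ratio, the Kesten--Stigum parameter $\kappa$, exceeds one. This confirmed the positive part of a conjecture in \cite{CEH} and extended the uniform results of \cite{PZ,SZ}.

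It remains to decide whether any estimator, efficient or not, succeeds when $\kappa\le1$. Sharp answers were available for graphs and, in part, for uniform hypergraphs with two communities. In this paper we find exactly which numbers of communities and hyperedge sizes make $\kappa=1$ the true threshold.

\subsection{Non-uniform hypergraph stochastic block model}

\begin{definition}[Non-uniform HSBM]\label{def:model}
Fix $K\ge2$, a finite set $\cL\subset\{2,3,\dots\}$ with maximum $L$, and constants $a_\ell>b_\ell>0$ for $\ell\in\cL$. Draw labels $\sigma_1,\dots,\sigma_N$ independently and uniformly from $[K]$. For each $\ell\in\cL$, every set of $\ell$ vertices is a hyperedge of $H$ independently. The probability is $a_\ell/\binom{N-1}{\ell-1}$ if its labels all agree, and $b_\ell/\binom{N-1}{\ell-1}$ otherwise.
\end{definition}

This is the model of \cite{DWZ}, with independent labels in place of a fixed balanced partition. A layer with $a_\ell=b_\ell$ is independent of everything else and can be discarded.

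\begin{definition}[Weak recovery]
Let $\agr(\hat\sigma,\sigma)=\max_\pi\frac1N\#\{v:\pi(\hat\sigma_v)=\sigma_v\}$, where $\pi$ ranges over permutations of $[K]$. Weak recovery is \emph{possible} if some estimator $\hat\sigma(H)$ achieves $\agr\ge1/K+\varepsilon$ with probability $1-o(1)$, for a fixed $\varepsilon>0$. It is \emph{impossible} if $\agr\to1/K$ in probability for every estimator. Estimators may be randomized and may use the parameters.
\end{definition}

\subsection{Main results}

For each layer, define the mean degree, the correlation and the signal-to-noise ratio by
\begin{equation}
d_\ell=b_\ell+\frac{a_\ell-b_\ell}{K^{\ell-1}},\qquad
\lambda_\ell=\frac{a_\ell-b_\ell}{K^{\ell-1}d_\ell},\qquad
\kappa_\ell=(\ell-1)d_\ell\lambda_\ell^2,
\end{equation}
and put $\kappa=\sum_{\ell\in\cL}\kappa_\ell$. Every pair $(\kappa_\ell,\lambda_\ell)\in(0,\infty)\times(0,1)$ occurs. At fixed $\kappa_\ell$, small $\lambda_\ell$ means large degree.

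Multiplying all $a_\ell,b_\ell$ by $t$ multiplies $\kappa$ by $t$ and preserves the $\lambda_\ell$ and the proportions $w_\ell=\kappa_\ell/\kappa$. The \emph{detection threshold} $\kappa_c$ is the infimum of $t\kappa$ over those $t$ for which weak recovery is possible.

\subsubsection{When the Kesten--Stigum bound is sharp}

\begin{theorem}\label{thm:sharp}
Suppose that
\begin{equation}\label{eq:list}
K=2,\ L\le6,\qquad\text{or}\qquad K=3,\ L\le3,\qquad\text{or}\qquad K=4,\ L=2.
\end{equation}
Then weak recovery is possible if $\kappa>1$ and impossible if $\kappa\le1$. For every $K$ and $\cL$ not satisfying \eqref{eq:list}, there are parameters with $\kappa_c<1$.
\end{theorem}

\begin{remark}
The ratio proposed in \cite{DWZ} is
$\mathrm{SNR}_\cL(K)=\big(\sum_\ell(\ell-1)d_\ell\lambda_\ell\big)^2\big/\sum_\ell(\ell-1)d_\ell$.
By the Cauchy--Schwarz inequality it is at most $\kappa$, with equality only when all $\lambda_\ell$ coincide. So the conjecture of \cite{DWZ} has to be read with $\kappa$ in place of $\mathrm{SNR}_\cL(K)$. In that form, it holds for all parameters exactly in the cases \eqref{eq:list}.
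\end{remark}

\subsubsection{Arbitrary numbers of communities and hyperedge sizes}

Let $\xi_a=\sqrt K(e_a-\one/K)\in\R^K$, so that $|\xi_a|^2=K-1$ and $\xi_a\cdot\xi_b=-1$ for $a\neq b$. For $a$ uniform in $[K]$ and $G$ a standard Gaussian vector, put
\begin{equation}
g(h)=g_K(h)=\frac1{K-1}\,\E\,\big|\E[\xi_a\mid\sqrt h\,\xi_a+G]\big|^2 .
\end{equation}
This is an increasing bijection from $[0,\infty)$ to $[0,1)$. For $m\in[0,1]$ and a vector $c=(c_\ell)_{\ell\in\cL}$ with nonnegative entries, define
\begin{gather}
J(m)=\int_0^m g^{-1}(x)\,dx,\qquad
S_\ell(m)=\frac{(1+(K-1)m)^\ell+(K-1)(1-m)^\ell-K}{\ell(\ell-1)K(K-1)},\\
\Theta(c)=\sup_{0<m\le1}\frac{\sum_\ell c_\ell S_\ell(m)}{J(m)},\qquad
\vartheta_{K,L}=\sup_{0<m\le1}\frac{S_L(m)}{J(m)} .
\end{gather}

\begin{theorem}\label{thm:general}
The following hold for all $K$ and $\cL$.
\begin{enumerate}
\item[(i)] Weak recovery is impossible if $\sum_\ell\lambda_\ell\kappa_\ell+\Theta\big(((1-\lambda_\ell)\kappa_\ell)_\ell\big)<1$.
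\item[(ii)] Weak recovery is possible if $\Theta\big((\kappa_\ell d_\ell/a_\ell)_\ell\big)>1$.
\item[(iii)] If $\max_\ell\lambda_\ell\to0$ with $w$ fixed, then $\kappa_c\to1/\Theta(w)$. The infimum of $\kappa_c$ over all parameters equals $1/\vartheta_{K,L}$.
\end{enumerate}
\end{theorem}

Thus no choice of bounded degrees gives a lower threshold than the $L$-uniform model at large degree.

\subsubsection{Detection below the bound at bounded degree}

\begin{theorem}\label{thm:gap}
Weak recovery is possible whenever $\kappa>1$. Moreover, $\kappa_c<1$ whenever
\begin{equation}
\Delta:=K-4+\sum_{\ell\in\cL}w_\ell\,(\ell-2)(K-2-2\lambda_\ell)>0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:four}
Let $K\ge4$. For every choice of the parameters, $\kappa_c=1$ if $K=4$ and $\cL=\{2\}$, and $\kappa_c<1$ otherwise.
\end{corollary}

In particular, with four communities, adding any informative layer of triples to a graph pushes the threshold below the Kesten--Stigum bound. The results are summarized below.
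\begin{center}
\begin{tabular}{c|ccc}
 & $\kappa_c=1$ for all parameters & $\kappa_c<1$ for some parameters & $\kappa_c<1$ for all parameters\\\hline
$K=2$ & $L\le6$ & $L\ge7$ & \\
$K=3$ & $L\le3$ & $L\ge4$ & \\
$K=4$ & $L=2$ & & $L\ge3$\\
$K\ge5$ & & & $L\ge2$
\end{tabular}
\end{center}

The impossibility proofs have three steps.
\begin{enumerate}
\item \textbf{Splitting:} replace a layer of strength $\kappa_\ell$ by a noiseless layer of strength $\lambda_\ell\kappa_\ell$ and a Gaussian tensor of strength $(1-\lambda_\ell)\kappa_\ell$. This can only increase the divergence from the model without communities.
\item \textbf{Contraction:} the noiseless layers merge vertices into small clusters. At worst, this multiplies the Gaussian strengths by the mean cluster size.
\item \textbf{Scalar inequalities:} prove that $J>S_L$ on $(0,1]$ in the cases \eqref{eq:list}.
\end{enumerate}
No step is computer-assisted.

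\subsection{Comparison with existing results}

For graphs, the bound is sharp for two communities \cite{MNS}, and for three and four communities at large degree \cite{MSS}. Two recent preprints \cite{OAI3,OAI4} remove the degree restriction through the reconstruction problem on trees, the four-state case with computer assistance. Our argument gives another proof of the resulting assortative SBM thresholds. Detection below the bound for larger $K$ was shown in \cite{AS,BMNN}.

For $\ell$-uniform hypergraphs with two communities, Gu and Polyanskiy \cite{GPo} proved sharpness for $\ell\le4$, and for all $\ell$ when $\lambda_\ell\ge1/5$. Gu and Pandey \cite{GPa} proved it for $\ell\le6$ at large degree. With computer assistance, Gu \cite{Gu} covered all assortative parameters for $\ell=5$, and $\lambda_6\ge1/46$ for $\ell=6$. That size seven is an obstruction at large degree is known from work on hypertrees and on testing \cite{GPo,GPa,YLFS}. Theorem~\ref{thm:sharp} closes the remaining range for $\ell=6$, allows arbitrary mixtures of sizes, and adds three communities with triples. We know of no earlier sharp converse at bounded degree for hypergraphs that are non-uniform or have more than two communities.

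Several ingredients come from earlier work. Information percolation \cite{PW,AB} compares a model with a noiseless one. Lindeberg arguments \cite{DAM,LM} compare it with a Gaussian one as the degree diverges. Inequality \eqref{eq:split} below uses both comparisons at once, which is why it loses nothing at the Kesten--Stigum point. Gaussian tensor models are solved in \cite{LM,CMX}. We need a version with known clusters, which we prove by the adaptive interpolation of \cite{BM}, with overlap concentration in the style of \cite{Bar}. Our lower bound on the free energy is a Guerra-type interpolation, as in \cite{KXZ}. The second-order expansion behind $\Delta$ follows \cite{Sly,RSZ,GPa}. Versions of Lemma~\ref{lem:scalar} for $(K,L)=(3,2)$, $(4,2)$ and $(2,6)$ appear in \cite{Sly}, \cite{MSS} and \cite{GPa}; we include short proofs.

Some questions are not settled here. For $K=2$, $L\ge7$ and for $K=3$, $L\ge4$, we do not find the exact set of parameters on which $\kappa_c=1$. We do not treat disassortative layers. The estimators below the Kesten--Stigum bound take exponential time.

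\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces the free energy and relates it to weak recovery. Section~\ref{sec:gauss} states the result on Gaussian models. Section~\ref{sec:blocks} lists the three statements from which the theorems are assembled, and Section~\ref{sec:proofs} proves them and the theorems. The appendices contain the remaining proofs and some standard lemmas.

\section{Preliminaries}\label{sec:prelim}

We write $C$ for constants that may depend on the model parameters but not on $N$. For a tuple $e=(v_1,\dots,v_\ell)\in[N]^\ell$, put
\[
X_e(\sigma)=K^{\ell-1}\one\{\sigma_{v_1}=\dots=\sigma_{v_\ell}\}-1,\qquad r_\ell=\frac{d_\ell}{\ell N^{\ell-1}} .
\]
Then $d_\ell(1+\lambda_\ell X_e)$ equals $a_\ell$ or $b_\ell$, according to whether the labels agree.

\begin{definition}[Observations and free energy]
A \emph{Poisson observation} of a function $Y(\sigma)\ge-1$ with strength $r$ is a Poisson variable of mean $r(1+Y(\sigma))$. A \emph{Gaussian observation} of a scalar or vector $Y(\sigma)$ with strength $r$ is $\sqrt r\,Y(\sigma)+G$. Observations are independent given $\sigma$. Their \emph{null law} is obtained by replacing every $Y$ by $0$.

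Let $Z$ be the likelihood ratio of the data, averaged over the prior on $\sigma$, with respect to the null law. The \emph{free energy} is $\frac{2}{(K-1)N}\E\log Z\ge0$.
\end{definition}

Let $\la\cdot\ra$ denote the posterior mean, and let $\phi(x)=x\log x-x+1$. By Lemma~\ref{lem:deriv}, the derivative of $\E\log Z$ in the strength of one observation is
\begin{equation}\label{eq:deriv}
\E\,\phi(1+\la Y\ra)\quad\text{(Poisson)},\qquad \tfrac12\,\E|\la Y\ra|^2\quad\text{(Gaussian)}.
\end{equation}

\begin{definition}[Poisson model]
The Poisson model at time $t$ consists of a Poisson observation of $\lambda_\ell X_e$ with strength $tr_\ell$, for every $\ell\in\cL$ and $e\in[N]^\ell$. We read the counts as multiplicities of hyperedges. \emph{Side information} at level $h$ is a Gaussian observation of each $\xi_{\sigma_v}$ with strength $h$. We write $f_N(t,h)$ for the free energy of both together.
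\end{definition}

\begin{lemma}\label{lem:poisson}
Order the vertices of each hyperedge in Definition~\ref{def:model} at random. Any event concerning $(\sigma,H)$ that has probability $1-o(1)$ in the Poisson model at time $1$ also has probability $1-o(1)$ in this model.
\end{lemma}

It therefore suffices to work with the Poisson model.

Let $\tau$ be a sample from the posterior, so that $\sigma$ and $\tau$ are i.i.d.\ given the data. The \emph{overlap matrix} is $R_{ab}=\frac1N\#\{v:\sigma_v=a,\tau_v=b\}$. Write $p$ and $q$ for its row and column sums, and put
\begin{equation}\label{eq:Q}
Q_\ell(R)=\frac{N^{-\ell}\sum_eX_e(\sigma)X_e(\tau)}{\ell(\ell-1)(K-1)}
=\frac{K^{2\ell-2}\sum_{a,b}R_{ab}^\ell-K^{\ell-1}\sum_a(p_a^\ell+q_a^\ell)+1}{\ell(\ell-1)(K-1)} .
\end{equation}
Then $N^{-\ell}\sum_e\E\la X_e\ra^2=\ell(\ell-1)(K-1)\,\E Q_\ell(R)$. Define also
\[
m_N=\frac1{(K-1)N}\sum_v\E|\la\xi_{\sigma_v}\ra|^2\in[0,1],\qquad R_m=\frac{1-m}{K^2}\one\one^{\mathsf T}+\frac mK I .
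\]
Symmetry between the labels gives $\E R=R_{m_N}$, and substitution gives $Q_\ell(R_m)=S_\ell(m)$.

By \eqref{eq:deriv}, $\partial_hf_N=m_N$. By Jensen's inequality, $m_N$ and $\partial_tf_N$ are nondecreasing in $t$ and $h$; both are bounded. Since $\phi''\ge d_\ell/a_\ell$ on $(0,a_\ell/d_\ell]$, we have
\begin{equation}\label{eq:dt}
\partial_tf_N\ \ge\ \sum_\ell\kappa_\ell^-\,\E Q_\ell(R)\ \ge\ \sum_\ell\kappa_\ell^-S_\ell(m_N)-o(1),\qquad \kappa_\ell^-:=\frac{\kappa_\ell d_\ell}{a_\ell},
\end{equation}
uniformly in $t$ and $h$. The second inequality holds because $x^\ell$ is convex on $[0,1]$ and each of $p,q$ is the empirical law of $N$ independent uniform labels.

\begin{lemma}\label{lem:link}
(a) If $\liminf_Nf_N(1,0)>0$, then weak recovery is possible.

(b) If $\limsup_Nf_N(t,0)=o(t-1)$ as $t\downarrow1$, then weak recovery is impossible.
\end{lemma}

We close with some facts about the scalar functions. By Lemma~\ref{lem:deriv}, $g'>0$ and $g'(0)=1$. The free energy of a single vertex with side information is $\Psi(h)=\int_0^hg$, and
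\begin{equation}\label{eq:young}
\Psi(h)\ge hm-J(m),\qquad\text{with equality at } m=g(h).
\end{equation}
The mutual information in that channel is $\frac{K-1}2(h-\Psi(h))$ and tends to $\log K$. Hence $J(1)=2\log K/(K-1)$. The binomial theorem gives
\begin{equation}\label{eq:S}
S_\ell(m)=\sum_{j=2}^{\ell}\binom{\ell-2}{j-2}\frac{(K-1)^{j-1}+(-1)^j}{K\,j(j-1)}\,m^j .
\end{equation}
The coefficients are nonnegative and nondecreasing in $\ell$. Both $S_\ell$ and $J$ are asymptotic to $m^2/2$ at zero, so $1\le\vartheta_{K,L}<\infty$. Finally, put
\[
\cG(c)=\max_{0\le m\le1}\Big[\sum_\ell c_\ell S_\ell(m)-J(m)\Big].
\]
This function is continuous and nonnegative, and it is positive exactly when $\Theta(c)>1$.

\section{A Gaussian model with known clusters}\label{sec:gauss}

\begin{definition}\label{def:gauss}
Fix a partition of $[N]$ into clusters $B$, and let $\chi=\frac1N\sum_B|B|^2$. Draw $\sigma$ uniformly among the labellings that are constant on each cluster. Given $\gamma_\ell\ge0$, make a Gaussian observation of $X_e$ with strength $\gamma_\ell/(\ell(\ell-1)N^{\ell-1})$, for every $\ell\in\cL$ and $e\in[N]^\ell$.
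\end{definition}

The clusters affect our bound only through their mean size $\chi$.

\begin{theorem}\label{thm:gauss}
Fix $\gamma$ and $A<\infty$. Uniformly over partitions with $\chi\le A$, the model of Definition~\ref{def:gauss} satisfies $\Var(\log Z)=O(N)$, and its free energy is at most $\cG(\chi\gamma)+o(1)$.
\end{theorem}

The proof is in Appendix~\ref{app:gauss}.

\section{Building blocks}\label{sec:blocks}

The first block places the sparse model between two Gaussian ones.

\begin{proposition}\label{prop:sandwich}
We have $\liminf_Nf_N(1,0)\ge\cG(\kappa^-)$. If $\beta:=\sum_\ell\lambda_\ell\kappa_\ell<1$, then also
\[
\limsup_Nf_N(1,0)\le\cG(\kappa^+),\qquad\kappa_\ell^+:=\frac{(1-\lambda_\ell)\kappa_\ell}{1-\beta}.
\]
\end{proposition}

Note that $\sum_\ell\kappa_\ell^+=(\kappa-\beta)/(1-\beta)$ equals one exactly when $\kappa=1$. The second block concerns the Gaussian channel alone.

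\begin{lemma}\label{lem:scalar}
Under \eqref{eq:list}, $J(m)>S_L(m)$ for all $m\in(0,1]$.
\end{lemma}

The third block concerns the local limit of the Poisson model at time $t$. This is a hypertree whose root has a uniform label. Each vertex has $\mathrm{Poisson}(td_\ell)$ child hyperedges of size $\ell$. Given the label of the parent, the $\ell-1$ new labels in a hyperedge $e$ have probability mass function $K^{1-\ell}(1+\lambda_\ell X_e)$.

Give each vertex side information at level $h$. Let $m_j=\E|\la\xi_{\sigma_{\rm root}}\ra|^2/(K-1)$, where the posterior uses generations $0,\dots,j$ and their side information. Then $m_0=g(h)$, and $m_j$ is nondecreasing in $j$.

\begin{lemma}\label{lem:tree}
(a) If $t\kappa>1$, there is $m_*>0$ such that $\sup_jm_j>m_*$ for every $h>0$.

(b) If $\kappa=1$ and $\Delta>0$, there is $m_*>0$ such that $\sup_jm_j>m_*$ for $t=1-\eta$ and $h=8\eta^2/\Delta$, for all small $\eta>0$.
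\end{lemma}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Upper bound: Proof of Proposition~\ref{prop:sandwich}}

\subsubsection{Splitting each layer}
For $\lambda\in(0,1)$ and $x\ge-1$,
\begin{equation}\label{eq:split}
\phi(1+\lambda x)\ \le\ \lambda^3\phi(1+x)+\lambda^2(1-\lambda)\frac{x^2}2 .
\end{equation}
Indeed, the right side minus the left side vanishes at $0$ together with its derivative. Its second derivative is
\[
\lambda^2\Big[\frac{\lambda}{1+x}+1-\lambda-\frac1{1+\lambda x}\Big]=\frac{\lambda^3(1-\lambda)x^2}{(1+x)(1+\lambda x)}\ge0 .
\]

For $u\in[0,1]$, make three observations for every tuple $e\in[N]^\ell$:
\begin{itemize}
\item a Poisson observation of $\lambda_\ell X_e$ with strength $(1-u)r_\ell$;
\item a Poisson observation of $X_e$ with strength $u\lambda_\ell^3r_\ell$;
\item a Gaussian observation of $X_e$ with strength $u\lambda_\ell^2(1-\lambda_\ell)r_\ell$.
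\end{itemize}
By \eqref{eq:deriv}, and by \eqref{eq:split} with $x=\la X_e\ra$, the free energy is nondecreasing in $u$.

At $u=0$ we have the Poisson model. At $u=1$ the data are a hypergraph $H^*$, all of whose hyperedges are monochromatic, and a Gaussian array $Y$. The array has the strengths of Definition~\ref{def:gauss} with $\gamma_\ell=(1-\lambda_\ell)\kappa_\ell$. Let $Z^*$ be the likelihood ratio of $H^*$ alone, and let $P_0$ be the null law of $Y$. The chain rule for relative entropy gives
\begin{equation}\label{eq:chain}
\frac{(K-1)N}2f_N(1,0)\le\E\log Z^*+\E\,\KL(P_{Y\mid H^*}\|P_0).
\end{equation}

\subsubsection{The clusters}
Take the connected components of $H^*$ as clusters. By Lemma~\ref{lem:local}, $H^*$ converges locally to a Galton--Watson hypertree with mean offspring $\sum_\ell(\ell-1)d_\ell\lambda_\ell^3=\beta<1$. This hypertree is finite almost surely and has mean size $1/(1-\beta)$.

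Write $B_v$ for the cluster of $v$, so that $\chi=\frac1N\sum_v|B_v|$. For each $M$, the average of $\min(|B_v|,M)$ converges in probability to its expectation on the hypertree. On the other hand, suppose every community has size $(1+o(1))N/K$. Counting self-avoiding paths then gives $\E[|B_v|\mid\sigma]\le\sum_j(\beta+o(1))^j$. Together these imply
\begin{equation}\label{eq:chi}
\chi\to1/(1-\beta)\quad\text{in probability.}
\end{equation}

Let $p(\tau)$ be the empirical law of a labelling $\tau$. The likelihood ratio of $H^*$ under $\tau$ is $T(\tau)\prod_{e\in H^*}(1+X_e(\tau))$, where
\[
T(\tau)=\exp\Big(-N\sum_\ell\frac{d_\ell\lambda_\ell^3}{\ell}\Big[K^{\ell-1}\sum_ap_a(\tau)^\ell-1\Big]\Big).
\]
By convexity and Taylor's formula,
\begin{equation}\label{eq:T}
\exp\big(-CN|p(\tau)-\one/K|^2\big)\le T(\tau)\le1 .
\end{equation}
The product over $e$ vanishes unless $\tau$ is constant on clusters. Hence
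\[
\log Z^*\le\Big(\sum_{e\in H^*}(|e|-1)+\#\{\text{clusters}\}-N\Big)\log K,
\]
where $|e|$ is the length of the tuple. A component that is a hypertree contributes zero to the bracket. The other components contain $o(N)$ vertices in expectation, and the degrees have bounded second moments. Therefore $\E\log Z^*=o(N)$.

\subsubsection{The Gaussian part}
Condition on $H^*$. Let $P'$ and $Z'$ be the law and the likelihood ratio of $Y$ in Definition~\ref{def:gauss}, for the clusters of $H^*$.

The posterior of $\sigma$ given $H^*$ is the prior of Definition~\ref{def:gauss} reweighted by $T$. Under that prior, the mean of $|p-\one/K|^2$ is at most $\chi/N$. By \eqref{eq:T} and Jensen's inequality, the normalized weight is at most $e^{C\chi}$. Thus $P_{Y\mid H^*}\le e^{C\chi}P'$, and
\[
\KL(P_{Y\mid H^*}\|P_0)\le C\chi+\E[\log Z'\mid H^*]\le C\chi+\E_{P'}\log Z'+\sqrt{e^{C\chi}\Var_{P'}(\log Z')} .
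\]
On the event $\chi\le2/(1-\beta)$, Theorem~\ref{thm:gauss} bounds the right side by $\frac{(K-1)N}2\big(\cG(\chi\gamma)+o(1)\big)$. The left side is always at most $CN$, by convexity of relative entropy. Inserting these bounds and \eqref{eq:chi} into \eqref{eq:chain} gives $\limsup_Nf_N(1,0)\le\cG(\gamma/(1-\beta))=\cG(\kappa^+)$.

\subsection{Lower bound: Proof of Proposition~\ref{prop:sandwich}}

Let $\Gamma=\sum_\ell\kappa_\ell^-S_\ell$, which is convex on $[0,1]$. Fix $m\in[0,1]$ and put $h=\Gamma'(m)$. By \eqref{eq:dt} and convexity,
\[
\frac d{dt}f_N(t,(1-t)h)\ge\Gamma(m_N)-hm_N-o(1)\ge\Gamma(m)-hm-o(1).
\]
Integrate over $[0,1]$, and use $f_N(0,h)=\Psi(h)$ together with \eqref{eq:young}. This gives $f_N(1,0)\ge\Gamma(m)-J(m)-o(1)$. \qed

\subsection{Scalar inequalities: Proof of Lemma~\ref{lem:scalar}}

By \eqref{eq:S} it suffices to treat $(K,L)=(3,3)$, $(4,2)$ and $(2,6)$. In each case we show that $g^{-1}>S_L'$ on $(0,1)$. Integration then gives the lemma.

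Given the output $y$ of the scalar channel, the posterior $\pi$ is proportional to $e^{z_a}$, where $z_a=\sqrt h\,\xi_a\cdot y$. We have $1-g=\frac K{K-1}\E\sum_{a\ne b}\pi_a\pi_b$. The density of $y$ with respect to the standard Gaussian is $K^{-1}e^{-(K-1)h/2}\sum_ae^{z_a}$. Therefore
\begin{equation}\label{eq:g}
1-g_K(h)=\frac{e^{-(K-1)h/2}}{K-1}\,\E\,\frac{\sum_{a\ne b}e^{z_a+z_b}}{\sum_ae^{z_a}},\qquad z_a=\sqrt h\,\xi_a\cdot G .
\end{equation}
Note that $\sum_az_a=0$. For $K=2$, formula \eqref{eq:g} reads $1-g_2(h)=e^{-h/2}\,\E\sech x$, with $x\sim N(0,h)$.

\subsubsection{Three communities, size three}
Formula \eqref{eq:g} becomes $1-g_3(h)=e^{-h}\E W$, where $W=\sum_ae^{-z_a}/\sum_ae^{z_a}$. Replacing $G$ by $-G$ replaces $W$ by $1/W$. So $\E W=\frac12\E(W+1/W)\ge1$, and
\[
g_3^{-1}(m)\ge-\log(1-m)>m+m^2/2=S_3'(m).
\]

\subsubsection{Four communities, size two}
In suitable coordinates, the $\xi_a$ are the points of $\{\pm1\}^3$ whose entries have product $1$. With $x,y,z$ independent $N(0,h)$, formula \eqref{eq:g} gives
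\[
1-g_4(h)=e^{-3h/2}\,\E\frac{\cosh2x}{\cosh x\cosh y\cosh z+\sinh x\sinh y\sinh z}
\ \ge\ e^{-3h/2}\,\E\frac{2\cosh x-\sech x}{\cosh y\cosh z}.
\]
The inequality follows by averaging over the sign of $z$ and using the convexity of $t\mapsto1/t$. The last expression equals $(1+g_2)(1-g_2)^2$. Hence
\[
g_4\le g_2+g_2^2-g_2^3 .
\]

In the binary channel, the posterior mean $\theta$ of the sign satisfies $d\theta=(1-\theta^2)\,dB$, where $B$ is a Brownian motion in the time $h$ (Lemma~\ref{lem:deriv}). Thus $g_2=\E\theta^2$ and $g_2'=\E(1-\theta^2)^2$. Since $\theta^2$ and $(1-\theta^2)^2$ are oppositely monotone in $\theta^2$, they are negatively correlated, and
\[
(\E\theta^4)'=6\,\E\big[\theta^2(1-\theta^2)^2\big]\le6g_2g_2' .
\]
So $\E\theta^4\le3g_2^2$, and $g_2'\le1-2g_2+3g_2^2$. As $1+2g_2-3g_2^2\ge0$, it follows that
\[
(g_2+g_2^2-g_2^3)'=(1+2g_2-3g_2^2)\,g_2'\le1-(2g_2-3g_2^2)^2 .
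\]
Therefore $g_4(h)<h$ for $h>0$, which says that $g_4^{-1}(m)>m=S_2'(m)$.

\subsubsection{Two communities, size six}
From $\sech x\ge e^{-x^2/2}$ we get $1-g_2(h)\ge e^{-h/2}(1+h)^{-1/2}$. Put $h=S_6'(m)=m+2m^3+m^5/5$. To prove $g_2(h)<m$, it is enough to show that
\begin{equation}\label{eq:six}
h+\log(1+h)<-2\log(1-m).
\end{equation}
Comparing power series gives
\[
e^{m+2m^3/3}-(1+h)\ge m^2\Big(\frac12-\frac76m+\frac{17}{24}m^2\Big)\ge0,
\]
because the quadratic has discriminant $-1/18$. So $\log(1+h)\le m+2m^3/3$. The right side of \eqref{eq:six} minus the left side is then at least $m^2P(m)$, where
\[
P(m)=1-2m+\frac{m^2}2+\frac{m^3}5+\frac{m^4}3+\frac{2m^5}7 .
\]
Now $P''\ge1$ on $[0,1]$, $P(3/4)>0.038$ and $0<P'(3/4)<0.11$. Hence $P\ge0.038-0.11^2/2>0$ on $[0,1]$. \qed

\subsection{Growth on the hypertree: Proof of Lemma~\ref{lem:tree}}

In this subsection, products of vectors are taken coordinatewise. We write $\overline u=\frac1K\sum_au_a$ and $\|u\|^2=\overline{u^2}$. A posterior $\pi$ is encoded by $u=K\pi-1$, so that $\|u\|^2=|\la\xi\ra|^2$. Constants do not depend on $j$ or $h$, and they are uniform for $t$ in a bounded set.

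Let $\mu$ be the law of $u$ at depth $j$. Write $m=m_j$ and $M_j=\E\|u\|^4$. By symmetry, $\E u=0$ and $\E u_au_b=m(K\one_{a=b}-1)$.

We will twice use the function
\[
F_\lambda(u,v)=\frac{\|u+v+uv-\overline{uv}\|^2}{1+\lambda\,\overline{uv}} .
\]
Its Taylor term of degree two in each variable is $\overline{u^2v^2}-(1+2\lambda)(\overline{uv})^2$. Suppose that $u$ and $v$ are independent, with covariances of the above form and parameters $m$ and $s$. Then $\E\,\overline{u^2v^2}=(K-1)^2ms$ and $\E(\overline{uv})^2=(K-1)ms$. So this term has expectation
\begin{equation}\label{eq:22}
(K-1)(K-2-2\lambda)\,ms .
\end{equation}

\subsubsection{One hyperedge}
Given the label $a$, the encoded posterior has law $(1+u_a)\mu$. Hence, given the root label $a$, the tuples $(u_1,\dots,u_{\ell-1})$ attached to the child hyperedges form a Poisson process with intensity $td_\ell W_a\,\mu^{\otimes(\ell-1)}$, where
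\[
W=1-\lambda_\ell+\lambda_\ell\prod_{i=1}^{\ell-1}(1+u_i).
\]
Put $v=W/\overline W-1$, and let $\nu$ be the image of $\sum_\ell td_\ell\overline W\mu^{\otimes(\ell-1)}$ under this map. The vectors $v$ are sufficient statistics for the root label. Given that label, they form a Poisson process with intensity $(1+v_a)\nu$. The measure $\nu$ is symmetric and has mean zero. Since $\lambda_\ell<1$, both $\overline W$ and the entries of $1+v$ are bounded away from zero.

Let $s=\frac1{K-1}\int\|v\|^2d\nu$. If only $u_1$ is nonzero, then $\overline W=1$ and $v=\lambda_\ell u_1$. If only $u_1$ and $u_2$ are nonzero, then $\overline W\|v\|^2=\lambda_\ell^2F_{\lambda_\ell}(u_1,u_2)$. Lemma~\ref{lem:taylor} and \eqref{eq:22} give
\begin{align}
s&=t\sum_\ell\kappa_\ell\Big[m+\frac{\ell-2}2(K-2-2\lambda_\ell)\,m^2\Big]+O\big(m\,\E\|u\|^3+m^3\big),\label{eq:s}\\
\int\|v\|^4d\nu&=\rho M_j+O(m^2),\qquad\rho:=t\sum_\ell\kappa_\ell\lambda_\ell^2 .\label{eq:v4}
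\end{align}
In particular, $s=t\kappa m+O(m^2)$.

\subsubsection{Combining the hyperedges}
Start from the posterior given the side information at the root. Reveal the child hyperedges at independent uniform times in $[0,1]$, and let $u(r)$ be the encoded posterior at time $r$. From the state $u$, a vector $v$ arrives with intensity $(1+\overline{uv})\nu$. It moves $u$ to
\[
u'=\frac{u+v+uv-\overline{uv}}{1+\overline{uv}} .
\]
Since $\nu$ has mean zero, for every smooth function $\varphi$ we have
\[
\frac d{dr}\E\varphi(u(r))=\E\int\big[(1+\overline{uv})\varphi(u')-\varphi(u)\big]\,d\nu(v).
\]
Let $m(r)=\E\|u(r)\|^2/(K-1)$, so that $m(0)=g(h)\le m$ and $m(1)=m_{j+1}$. Observe that $(1+\overline{uv})\|u'\|^2=F_1(u,v)$. Lemma~\ref{lem:taylor} and \eqref{eq:22} give
\begin{align}
m'(r)&=s+(K-4)\,m(r)s+O\Big(s\,\E\|u(r)\|^3+m(r)\int\|v\|^3d\nu\Big),\label{eq:mr}\\
\frac d{dr}\E\|u(r)\|^4&=\int\|v\|^4d\nu+O(m(r)s).\label{eq:Mr}
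\end{align}
The error term in \eqref{eq:mr} is also $O(m(r)s)$. So $m(r)=O(m)$, and then
\begin{equation}\label{eq:first}
m(r)=g(h)+rs+O(m^2).
\end{equation}

\subsubsection{Conclusion}
(a) By \eqref{eq:first}, $m_{j+1}\ge t\kappa m_j-Cm_j^2$. The sequence starts at $g(h)>0$, and it grows geometrically until it exceeds $m_*=(t\kappa-1)/(2C)$.

(b) Here $\rho\le\max_\ell\lambda_\ell^2<1$. For small $h$ we have $g(h)\ge h/2$ and $M_0\le Ch^2$. The latter holds because, in the scalar channel, $|u_a|\le C\max_b|z_b|\le C(h+\sqrt h\,|G|)$.

By \eqref{eq:v4} and \eqref{eq:Mr}, $\E\|u(r)\|^4\le\rho M_j+Cm_j^2$ for all $r\in[0,1]$. Since $m_j$ is nondecreasing, induction gives $M_j\le Cm_j^2/(1-\rho)$. By the Cauchy--Schwarz inequality, all third moments in \eqref{eq:s} and \eqref{eq:mr} are then $O(m^{3/2})$.

Now integrate \eqref{eq:mr}, using \eqref{eq:s}, \eqref{eq:first} and $t\kappa=1-\eta$. We obtain
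\[
m_{j+1}-m_j\ge g(h)(1-Cm)-\eta m+\frac\Delta2m^2-C\eta m^2-Cm^{5/2}.
\]
Choose $m_*$ small enough, independently of $\eta$. For $m\le m_*$ and small $\eta$, the right side is at least
\[
\frac h4-\eta m+\frac\Delta4m^2\ge\frac h4-\frac{\eta^2}\Delta=\frac h8 .
\]
So $m_j$ exceeds $m_*$ after finitely many steps. \qed

\subsection{Proof of Theorem~\ref{thm:gap}}

Suppose that $m_j>m_*$ for some $j$, some $t<1$ and some $h>0$. Apply the hypertree estimator of $\xi_{\sigma_v}$ to the depth-$j$ neighbourhood of $v$. By Lemma~\ref{lem:local}, its mean squared error converges to the value on the hypertree. The posterior mean does at least as well, so $\liminf_Nm_N(t,h)\ge m_j$. Using $\partial_hf_N\le1$, the bound \eqref{eq:dt}, and the monotonicity of $m_N$, we get
\begin{equation}\label{eq:area}
f_N(1,0)\ge f_N(1,h)-h\ge(1-t)\sum_\ell\kappa_\ell^-S_\ell(m_*)-h-o(1).
\end{equation}

If $\kappa>1$, fix $t\in(1/\kappa,1)$ and take $h$ small. By Lemma~\ref{lem:tree}(a) and \eqref{eq:area}, $\liminf_Nf_N(1,0)>0$. Lemma~\ref{lem:link}(a) then gives weak recovery.

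If $\Delta>0$, rescale the parameters so that $\kappa=1$, and apply Lemma~\ref{lem:tree}(b). In \eqref{eq:area}, the first term is of order $\eta$, while $h$ is of order $\eta^2$. So $\liminf_Nf_N(1,0)>0$. Since $\partial_tf_N$ is bounded, also $\liminf_Nf_N(t',0)>0$ for some $t'<1$. Lemma~\ref{lem:link}(a), applied to the parameters scaled by $t'$, gives $\kappa_c\le t'<1$. \qed

\subsection{Proof of Theorem~\ref{thm:general}}

The hypothesis of (i) says that $\beta<1$ and $\Theta(\kappa^+)<1$. Both remain true when the parameters are scaled by $t$ slightly larger than one. For such $t$, Proposition~\ref{prop:sandwich} gives $f_N(t,0)\to0$, and Lemma~\ref{lem:link}(b) applies. Part (ii) follows from the lower bound in Proposition~\ref{prop:sandwich} and Lemma~\ref{lem:link}(a).

Since $\Theta$ is homogeneous, parts (i) and (ii) give
\[
\Theta\big((w_\ell d_\ell/a_\ell)_\ell\big)\le\frac1{\kappa_c}\le\sum_\ell w_\ell\lambda_\ell+\Theta\big((w_\ell(1-\lambda_\ell))_\ell\big).
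\]
As $\max_\ell\lambda_\ell\to0$, we have $d_\ell/a_\ell\to1$, and both sides tend to $\Theta(w)$. The right side is always at most $\vartheta_{K,L}$, because $S_\ell\le S_L$ and $\vartheta_{K,L}\ge1$. Finally, $\Theta(w)\to\vartheta_{K,L}$ as $w_L\to1$. This proves (iii). \qed

\subsection{Proof of Theorem~\ref{thm:sharp} and Corollary~\ref{cor:four}}

Assume \eqref{eq:list}. The case $\kappa>1$ is covered by Theorem~\ref{thm:gap}. Let $\kappa\le1$, so that $\beta<1$. Scale the parameters by $t>1$ close to one. The new values of $\kappa_\ell^+$ sum to
\[
\frac{t(\kappa-\beta)}{1-t\beta}\le1+\eta,\qquad\text{with }\eta=C(t-1).
\]
By Proposition~\ref{prop:sandwich},
\[
\limsup_Nf_N(t,0)\le\max_{0\le m\le1}\big[\eta S_L(m)-(J(m)-S_L(m))\big].
\]
By Lemma~\ref{lem:scalar}, every maximizer $m_\eta$ tends to zero with $\eta$. The maximum is therefore at most $\eta S_L(m_\eta)=o(t-1)$. By Lemma~\ref{lem:link}(b), weak recovery is impossible.

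Now suppose that \eqref{eq:list} fails.
\begin{itemize}
\item If $K\ge5$, or if $K=4$ and $L\ge3$, then $\Delta>0$ for all parameters, because every $\lambda_\ell<1$. With Theorem~\ref{thm:gap} and the case $(K,L)=(4,2)$ above, this also proves Corollary~\ref{cor:four}.
\item If $K=3$ and $L\ge4$, then $\Delta\to L-3>0$ as $w_L\to1$ and $\lambda_L\to0$. Theorem~\ref{thm:gap} applies.
\item If $K=2$ and $L\ge7$, then $\vartheta_{2,L}\ge S_7(1)/J(1)=3/(4\log2)>1$. Theorem~\ref{thm:general}(iii) applies. \qed
\end{itemize}

\appendix

\section{Proof of Theorem~\ref{thm:gauss}}\label{app:gauss}

Multiply all strengths in Definition~\ref{def:gauss} by $t\in[0,1]$, and add side information at level $h$. Denote the data by $D$ and the free energy by $f(t,h)$. Let $m(t,h)$ be the analogue of $m_N$. As before, $\E R=R_{m(t,h)}$, and \eqref{eq:deriv} gives
\begin{equation}\label{eq:HJ}
\partial_hf=m,\qquad\partial_tf=\sum_\ell\gamma_\ell\,\E Q_\ell(R).
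\end{equation}
Put $\Gamma=\sum_\ell\gamma_\ell S_\ell$, $\Gamma^*(h)=\max_{0\le x\le1}[hx-\Gamma(x)]$ and $\bar h=1+\Gamma'(1)$. Constants may depend on $\gamma$ and $A$.

\subsection{Concentration of the likelihood ratio}

For $h\le\bar h$, the data have the form $V(\sigma)+G$, with $|V(\tau)|^2\le CN$ for all $\tau$. The likelihood ratio $Z$ is the prior average of
\[
\exp\big(V(\tau)\cdot(V(\sigma)+G)-|V(\tau)|^2/2\big).
\]
So $\log Z$ is $C\sqrt N$-Lipschitz in $G$. Relabelling a cluster $B$ in $\sigma$ changes $V(\tau)\cdot V(\sigma)$ by at most $C|B|$, uniformly in $\tau$. Lemma~\ref{lem:var} gives
\begin{equation}\label{eq:varZ}
\Var(\log Z)\le CN+C\sum_B|B|^2\le CN .
\end{equation}
The same proof applies after adding a Gaussian observation of bounded strength of a bounded function of each label.

\subsection{Concentration of the overlap}

\begin{lemma}\label{lem:overlap}
Uniformly in $t\in[0,1]$, we have $\int_0^{\bar h}\E\|R-R_{m(t,h)}\|_F\,dh\le CN^{-1/4}$.
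\end{lemma}

\begin{proof}
Let $\pi_v$ be the posterior law of $\sigma_v$, and put $\bar R=\E[R\mid D]=\frac1N\sum_v\pi_v\pi_v^{\mathsf T}$. Write $\Cov_{uv}$ for the posterior covariance matrix of $\xi_{\sigma_u}$ and $\xi_{\sigma_v}$. Then
\[
\E\|R-\bar R\|_F^2=\frac1{N^2}\sum_{u,v}\E\Big[\la\one\{\sigma_u=\sigma_v\}\ra^2-(\pi_u\cdot\pi_v)^2\Big]\le\frac C{N^2}\sum_{u,v}\E\|\Cov_{uv}\|_F .
\]
By Lemma~\ref{lem:deriv}, $\sum_{u,v}\E\|\Cov_{uv}\|_F^2=(K-1)N\,\partial_hm$. Thus $\E\|R-\bar R\|_F\le C(\partial_hm/N)^{1/4}$. Since $0\le m\le1$, the integral of this bound over $[0,\bar h]$ is at most $CN^{-1/4}$.

It remains to control $\bar R$. Fix a unit vector $y\in\R^K$ and $\epsilon\in(0,1)$. Add a Gaussian observation of each $y_{\sigma_v}$ with strength $r\le\epsilon$. Let $Z_r$ and $\la\cdot\ra_r$ be the new likelihood ratio and posterior mean. Apply \eqref{eq:deriv} with the posterior given $D$ as the prior. This gives
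\[
U:=\frac2{N\epsilon}\,\E[\log Z_\epsilon-\log Z\mid D]=\frac1{N\epsilon}\int_0^\epsilon\sum_v\E\big[\la y_{\sigma_v}\ra_r^2\mid D\big]\,dr\ \ge\ y^{\mathsf T}\bar Ry .
\]
The new observations can be simulated from an additional amount $\epsilon$ of side information. Hence $\E U\le y^{\mathsf T}R_{m(t,h+\epsilon)}y$. By \eqref{eq:varZ}, $\Var U\le C/(N\epsilon^2)$.

The variable $y^{\mathsf T}(\bar R-R_{m(t,h)})y$ has mean zero, so its mean absolute value is twice the mean of its positive part. Therefore
\[
\E\big|y^{\mathsf T}(\bar R-R_{m(t,h)})y\big|\le\frac C{\epsilon\sqrt N}+C\big(m(t,h+\epsilon)-m(t,h)\big).
\]
The integral of the last difference over $[0,\bar h]$ is at most $\epsilon$. Take $\epsilon=N^{-1/4}$. Since $\bar R$ is symmetric, finitely many choices of $y$ determine all its entries.
\end{proof}

\subsection{Interpolation}

Each $Q_\ell$ is a polynomial. So \eqref{eq:HJ} and Lemma~\ref{lem:overlap} give $\partial_tf=\Gamma(m)+\mathcal E(t,h)$, where $\int_0^{\bar h}|\mathcal E(t,h)|\,dh\le CN^{-1/4}$.

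Let $\delta=N^{-1/8}$. For $x\in[0,\delta]$, solve
\[
h_x'(u)=\Gamma'\big(m(1-u,h_x(u))\big),\qquad h_x(0)=x,\qquad0\le u\le1 .
\]
The right side is continuous in $u$, and it is Lipschitz and nondecreasing in $h$. So the solution exists, stays below $\bar h$, and satisfies $h_{x'}(u)-h_x(u)\ge x'-x$ for $x'>x$. Averaging over $x$ shows that, for some $x\in[0,\delta]$,
\[
\int_0^1|\mathcal E(1-u,h_x(u))|\,du\le CN^{-1/4}/\delta=C\delta .
\]
Along this path,
\[
\frac d{du}f(1-u,h_x(u))=m\Gamma'(m)-\Gamma(m)-\mathcal E=\Gamma^*(h_x'(u))-\mathcal E .
\]
Put $h=h_x(1)-x$. Integrate, and use the convexity of $\Gamma^*$ and $0\le\partial_hf\le1$. We obtain
\begin{equation}\label{eq:interp}
f(1,0)\le f(1,x)\le f(0,h)-\Gamma^*(h)+C\delta .
\end{equation}

\subsection{Averaging over the clusters}

At $t=0$ the clusters are independent, and a cluster $B$ receives side information of total strength $|B|h$. So $f(0,h)=\frac1N\sum_B\Psi(|B|h)$.

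Put $m_B=g(|B|h)$ and $\bar m=\frac1N\sum_B|B|m_B$. By the equality case of \eqref{eq:young} and the bound $\Gamma^*(h)\ge h\bar m-\Gamma(\bar m)$,
\[
f(0,h)-\Gamma^*(h)\le\Gamma(\bar m)-\frac1N\sum_BJ(m_B).
\]
For $j\ge2$, Jensen's inequality and the Cauchy--Schwarz inequality give
\[
\bar m^j\le\Big(\frac1N\sum_B|B|\,m_B^{j/2}\Big)^2\le\frac\chi N\sum_Bm_B^j .
\]
By \eqref{eq:S}, $\Gamma$ is a nonnegative combination of such powers. Hence
\[
f(0,h)-\Gamma^*(h)\le\frac1N\sum_B\big[\chi\Gamma(m_B)-J(m_B)\big]\le\cG(\chi\gamma),
\]
since there are at most $N$ clusters and $\cG\ge0$. Together with \eqref{eq:varZ} and \eqref{eq:interp}, this proves Theorem~\ref{thm:gauss}. \qed

\section{Deferred proofs}

\subsection{Proof of Lemma~\ref{lem:poisson}}

Condition on $\sigma$, and let $p_e=O(1/N)$ be the probability of an $\ell$-set $e$ in Definition~\ref{def:model}. In the Poisson model, each ordering of $e$ has intensity $(1+O(1/N))p_e/\ell!$. The tuples with a repeated vertex have total intensity $O(1)$. So the total intensity is $\sum_ep_e+O(1)$.

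Since $1-p\le e^{-p}$, the probability of an ordered simple hypergraph $H$ in Definition~\ref{def:model} is at most $\exp(C+C|H|/N)$ times its probability in the Poisson model. The lemma follows, because $|H|\le CN$ with probability $1-o(1)$. \qed

\subsection{Proof of Lemma~\ref{lem:link}}

(a) Write $Z=K^{-N}\sum_\tau\Lambda_\tau$, where $\Lambda_\tau$ is the likelihood ratio of $H$ under the labelling $\tau$. Since $b_\ell>0$, adding one hyperedge changes $\log Z$ by at most $C$. Changing one label changes the intensity of $H$ by at most $C$ in total variation, and so it changes $\E[\log Z\mid\sigma]$ by at most $C$. By Lemma~\ref{lem:var}, $\Var(\log Z)\le CN$. Hence $Z\ge e^{2\varepsilon N}$ with probability $1-o(1)$, for some $\varepsilon>0$.

For a fixed $\tau$ with overlap matrix $R$, the Poisson exponential formula gives
\[
\E[\Lambda_\tau\mid\sigma]=\exp\Big(\sum_\ell r_\ell\lambda_\ell^2\sum_eX_e(\sigma)X_e(\tau)\Big)=\exp\Big((K-1)N\sum_\ell\kappa_\ell Q_\ell(R)\Big).
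\]
As $Q_\ell(R_0)=0$, there is $\delta>0$ such that this is at most $e^{\varepsilon N}$ whenever $\|R-R_0\|_F\le\delta$. By Markov's inequality, such labellings carry posterior mass $o(1)$ with probability $1-o(1)$.

A posterior sample $\tau$ therefore has $\|R-R_0\|_F>\delta$ with probability $1-o(1)$. Its row and column sums tend to $1/K$. Now consider any matrix $R\ne R_0$ with all row and column sums equal to $1/K$. The sums $\sum_aR_{a\pi(a)}$ average to $1/K$ over the permutations $\pi$. They are not all equal, because permutation matrices span the space of matrices whose row and column sums all coincide. So one of these sums exceeds $1/K$. By compactness, $\agr(\tau,\sigma)\ge1/K+\varepsilon'$ with probability $1-o(1)$, for some $\varepsilon'>0$.

(b) The function $t\mapsto f_N(t,0)$ is convex and nonnegative. So $\partial_tf_N(1,0)\le f_N(t,0)/(t-1)$ for $t>1$, and the hypothesis gives $\partial_tf_N(1,0)\to0$.

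By \eqref{eq:dt}, $\E Q_L(R)\to0$. By \eqref{eq:Q}, this means that $\E\big[K^{2L-2}\sum_{a,b}R_{ab}^L\big]\to1$. Strict convexity forces $R\to R_0$ in probability, and hence $\E Q_2(R)\to0$.

For an estimator $\hat\sigma$, put
\[
O_{ab}=\frac1N\sum_v\one\{\hat\sigma_v=a\}\big(\one\{\sigma_v=b\}-1/K\big).
\]
Then $\agr-1/K=\max_\pi\sum_aO_{a\pi(a)}$, and
\[
\E\sum_{a,b}O_{ab}^2=\frac1{KN^2}\sum_{u,v}\E\big[\one\{\hat\sigma_u=\hat\sigma_v\}\la X_{(u,v)}\ra\big]\le C\sqrt{\E Q_2(R)}\to0 .\qquad\qed
\]

\section{Technical lemmas}

\begin{lemma}[Derivatives, {\cite{GSV1,GSV2,LS}}]\label{lem:deriv}
Let $\sigma$ have any prior on a finite set, and consider finitely many observations. As a function of the strength $r$ of one observation of $Y$, the quantity $\E\log Z$ has the derivative given in \eqref{eq:deriv}.

For a Gaussian observation, run in continuous time $r$, the posterior mean solves $d\la Y\ra=\Cov(Y)\,dB$. Here $B$ is a standard Brownian motion and $\Cov(Y)$ is the posterior covariance. In particular, $\frac d{dr}\E|\la Y\ra|^2=\E\|\Cov(Y)\|_F^2$.
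\end{lemma}

\begin{lemma}[Variance bounds, {\cite{BLM,LP}}]\label{lem:var}
(i) A function of independent variables that changes by at most $c_i$ when the $i$-th variable changes has variance at most $\sum_ic_i^2$.

(ii) An $M$-Lipschitz function of a standard Gaussian vector has variance at most $M^2$.

(iii) A function of a Poisson process of total intensity $n$ that changes by at most $M$ when a point is added has variance at most $M^2n$.
\end{lemma}

\begin{lemma}[Local limit]\label{lem:local}
Consider the Poisson model with any $d_\ell\ge0$ and $\lambda_\ell\in[0,1]$. For fixed $j$, the labelled depth-$j$ neighbourhoods of two distinct fixed vertices converge in total variation to two independent copies of the first $j$ generations of the hypertree of Section~\ref{sec:blocks}.
\end{lemma}

\begin{proof}
This is the usual exploration coupling; see \cite{MNS,FSZ}. With probability $1-o(1)$, all communities have size $(1+o(1))N/K$. Suppose that only a bounded number of vertices has been exposed. The hyperedges that meet the current vertex and otherwise consist of distinct new vertices then form a Poisson process, whose intensity on label patterns is within $o(1)$ of that of the hypertree. All other unexposed hyperedges at that vertex have total intensity $o(1)$. Finally, the size of the first $j$ generations of the hypertree is finite almost surely.
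\end{proof}

\begin{lemma}[Expansion in independent centred variables]\label{lem:taylor}
Let $F$ be smooth on a neighbourhood of a product of $n$ compact convex sets, each containing $0$. Let $u_1,\dots,u_n$ be independent and centred, with values in these sets. Put $\alpha_i=\E|u_i|^2$ and $\beta_i=\E|u_i|^3$.

Let $F_i$ be the restriction of $F$ to the $i$-th variable, the others being zero. Let $F_{ik}$ be the term of the Taylor series at $0$ that has degree two in $u_i$, degree two in $u_k$ and degree zero in the other variables. Then
\[
\E F=F(0)+\sum_i\E[F_i(u_i)-F(0)]+\sum_{i<k}\E F_{ik}(u_i,u_k)+O\Big(\sum_{i\ne k}\alpha_i\beta_k+\sum_{i<k<l}\alpha_i\alpha_k\alpha_l\Big).
\]
In particular, everything after the first sum is $O\big(\sum_{i<k}\alpha_i\alpha_k\big)$.
\end{lemma}

\begin{proof}
In each variable, write the identity operator as the sum of three operators: evaluation at $0$, the linear Taylor term, and the second-order remainder. Expand the product of these sums. Every term containing a linear factor has mean zero.

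By the integral form of the remainder, the term with remainders in a set $I$ of variables is $O(\prod_{i\in I}|u_i|^2)$. For $I=\{i\}$, it has the same mean as $F_i-F(0)$. For $I=\{i,k\}$, it equals $F_{ik}+O(|u_i|^3|u_k|^2+|u_i|^2|u_k|^3)$. Taking expectations completes the proof.
\end{proof}

\end{document}
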